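# Augmentation varieties of Legendrian links and tangles compute Khovanov–Rozansky homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Henry–Rutherford and Su showed that ruling polynomials count the points of augmentation varieties of Legendrian links and tangles. In the $\mathbb Z/2$-graded case we determine the cohomology behind these counts. For every oriented Legendrian link in $\mathbb R^3$, the weight-graded, equivariant, compactly supported cohomology of the augmentation variety is the part of triply graded Khovanov–Rozansky homology in $a$-degree $tb$. In particular it depends only on the smooth link type and on $tb$. The result extends to tangles with boundary conditions. It also implies that the Khovanov–Rozansky bound on $tb$ is sharp exactly when the HOMFLY-PT bound is.

## 1. Introduction

### 1.1. Notation

Let $\Lambda\subset\mathbb R^3$ be an oriented Legendrian link with $\nu$ components, given by a front with one base point on each component. The orientation defines a $\mathbb Z/2$-valued Maslov potential. Let $\mathrm{Aug}(\Lambda)$ be the affine variety of $\mathbb Z/2$-graded augmentations of the Chekanov–Eliashberg algebra, as in [HR, Su1]. The torus $T_\Lambda=\mathbb G_m^\nu$ acts on it: the value at a crossing of component $i$ over component $j$ is multiplied by $z_i/z_j$.

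Varieties are taken over a finite field, and cohomology is geometric with coefficients $\Bbbk=\overline{\mathbb Q}_\ell$. By the usual comparison theorems, the results also hold over $\mathbb C$ with Deligne's weight filtration. If a torus $T$ acts on $Y$, put
$$H^*_{c,T}(Y)=H^*(BT,\pi_!\Bbbk),\qquad \pi:[Y/T]\to BT.$$

Let $R=\Bbbk[x_1,\dots,x_m]$ with $\deg x_i=2$, and let $B_i=R\otimes_{R^{s_i}}R$. The Rouquier complex of the positive crossing $\sigma_i$ is $B_i\to R$, in degrees $0,1$. That of $\sigma_i^{-1}$ is $R\to B_i(2)$, in degrees $-1,0$. Let $\beta\in\mathrm{Br}_m$ have closure $L$. Apply $HH^i$ termwise to its Rouquier complex and take cohomology. We denote the result by
$$KR^A(L),\qquad A=\mathrm{wr}(\beta)-m+2i.$$
It is bigraded by homological degree $t$ and internal degree $w$. Up to an overall shift of $(t,w)$, it is an invariant of $L$ [KR, Kh].

Writing transverse push-offs as closed braids gives the known bound [Wu, DGR]
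$$KR^A(\Lambda)=0\quad\text{for }A<tb(\Lambda)+|\mathrm{rot}(\Lambda)|,\tag{1}$$
where $\mathrm{rot}$ is the total rotation number. For a knot, the reduced homology $\overline{KR}$ satisfies $KR^A\cong(\overline{KR}^{A+1}\oplus\overline{KR}^{A-1})\otimes\Bbbk[x]$, up to shifts of the summands.

### 1.2. Previous results

Henry and Rutherford [HR] proved that ruling polynomials count the $\mathbb F_q$-points of augmentation varieties of links. Su [Su1] extended this to tangles with boundary conditions. By Rutherford's theorem [Ru], the $2$-graded ruling polynomial $R^2_\Lambda(z)=\sum_\rho z^{-\chi(\rho)}$ is the coefficient of the HOMFLY-PT polynomial in the $a$-degree determined by $tb$. The counting formulas have since been extended to graphs [ABS], to higher rank [LR] and to homotopy cardinalities [GH].

For cohomology, Su [Su2] proved that the mixed Hodge structure of the augmentation variety is, up to a shift, an invariant of *Legendrian* isotopy. Comparisons with Khovanov–Rozansky homology are known in the following cases:

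- closures of positive braids (Shende–Treumann–Zaslow [STZ]);
- open Richardson varieties (Galashin–Lam [GL]);
- braid varieties of arbitrary positive braids (Trinh [T1]), which are related to augmentation varieties by Casals–Gorsky–Gorsky–Simental [CGGS].

All these varieties come from positive braids. For general links the geometry is quite different. For example, augmentation varieties can be disconnected [CP]. To my knowledge, only the equality of Euler characteristics was known for general links.

### 1.3. New results

**Theorem A.** *For every oriented Legendrian link $\Lambda$ there are integers $t_0,w_0$ such that, for all $k$ and $w$,*
$$\mathrm{gr}^W_wH^k_{c,T_\Lambda}(\mathrm{Aug}(\Lambda))\;\cong\;KR^{tb(\Lambda)}(\Lambda)^{\,k-w+t_0,\;w+w_0}.$$

There is no hypothesis on $\Lambda$ or on the singularities of $\mathrm{Aug}(\Lambda)$. For fronts in a standard position the shifts are given by (8) below. Taking Euler characteristics recovers, up to a monomial, the point count of [HR] combined with [Ru].

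The next theorem lifts the main theorem of [Su1], in the $2$-graded case, from point counts to cohomology.

**Theorem B.** *Let $\mathcal T$ be a Legendrian tangle with $n_R$ right endpoints and $b$ base points, with every right cusp marked. Let $\rho_L,\rho_R$ be $2$-graded normal rulings of its two ends. There is an explicit Legendrian link $\widehat{\mathcal T}$ closing up $\mathcal T$, with $\nu$ components say, such that Su's variety with these boundary conditions satisfies*
$$\mathrm{gr}^WH^*_{c,T_{\widehat{\mathcal T}}}\big(\mathrm{Aug}_2(\mathcal T,\epsilon_{\rho_L},\rho_R)\big)\cong KR^{tb(\widehat{\mathcal T})}(\widehat{\mathcal T})\otimes H_c^*(\mathbb G_m)^{\otimes(b+n_R/2-\nu)},$$
*with gradings as in Theorem A.*

**Corollary C.** *For an oriented Legendrian link $\Lambda$ the following are equivalent:*

1. *$KR^{tb(\Lambda)}(\Lambda)\neq0$;*
2. *$\Lambda$ has a $2$-graded normal ruling;*
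3. *the HOMFLY-PT bound on $tb(\Lambda)$ is sharp.*

The equivalence of 2 and 3 is Rutherford's. The new implication is that 1 implies the others.

**Corollary D.** *Let $\Lambda$ be a knot.*

1. *$\mathrm{gr}^WH_c^*(\mathrm{Aug}(\Lambda))\cong\overline{KR}^{tb+1}(\Lambda)$, with gradings as in Theorem A. So the compactly supported Betti numbers and weights of $\mathrm{Aug}(\Lambda)$, measured from the top degree, depend only on $tb$ and the smooth knot type.*
2. *There is an integer $C$ such that $\mathrm{gr}^W_{C-2p}H_c^k(\mathrm{Aug}(\Lambda))\cong\mathrm{gr}^W_{C+2p}H_c^{k+2p}(\mathrm{Aug}(\Lambda))$ for all $k,p$.*
3. *$\dim\overline{KR}^{tb+1}(\Lambda)\le 2R^2_\Lambda(2)$.*

We treat only the grading by $\mathbb Z/2$. The $\mathbb Z$-graded varieties distinguish Chekanov's pair of knots, so their cohomology is not determined by the smooth type and $tb$.

### 1.4. Method

A vertical slice of a front carries a stack of flagged, acyclic, $2$-periodic complexes, as in [Su1, Ha]. Its points are indexed by affine permutations, much like the bounded affine permutations of [KLS]. We construct a functor $\Psi$ from sheaves on this stack to the finite Hecke category. On one double coset, it realizes the "flattening" of affine braids to ordinary braids considered in [E].

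The functor $\Psi$ commutes with crossings of parallel strands. The main issue is a crossing of antiparallel strands. There $\Psi$ commutes only up to error terms, and we show that these do not contribute in $a$-degree $tb$.

## 2. The Hecke category

Let $B\subset GL_m$ be the lower triangular subgroup. Let $\mathcal H_m$ be the bounded derived category of mixed sheaves on $B\backslash GL_m/B$. We write convolution as juxtaposition. Let $\Delta_v$ be the extension by zero of $\Bbbk_{BvB}$, so that $\mathbf 1=\Delta_1$ is the unit.

The assignment $\sigma_i\mapsto\Delta_{s_i}$ attaches an invertible object to every braid [Ro], and we use the same symbol for both. The positive lift $\tilde v$ of $v\in S_m$ gives $\Delta_v$. Its inverse is, up to shift and twist, the $*$-extension of the constant sheaf on $Bv^{-1}B$. We write $\Gamma_m$ for the positive half twist.

The notation $\mathrm{Hom}^*$ means geometric Ext groups with their Frobenius action. For a set $S$ of objects, $\langle S\rangle$ is the triangulated subcategory generated by their Tate twists. Whether a group vanishes, or a given map is an isomorphism, may be checked over $\overline{\mathbb F}_q$. Put
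$$\mathrm{tr}_m(M)=\mathrm{Hom}^*_{\mathcal H_m}(\mathbf 1,M).$$
For a braid $\gamma$ we have $\mathrm{tr}_m(\gamma M)\cong\mathrm{Hom}^*(\gamma^{-1},M)\cong\mathrm{tr}_m(M\gamma)$.

Let $C_i$ be the constant sheaf on the minimal parabolic $P_i=\overline{Bs_iB}$. There are distinguished triangles
$$\sigma_i\to C_i\to\mathbf 1,\qquad \mathbf 1\to C_i[2](1)\to\sigma_i^{-1}.\tag{2}$$
The map from the $!$-extension to the $*$-extension of $\Bbbk_{Bs_iB}$ gives, for every conjugate $\tau$ of a generator, a map
$$\tau\longrightarrow\tau^{-1}[-2](-1)\quad\text{with cone in }\langle\mathbf 1\rangle.\tag{3}$$

The next two lemmas are standard; compare [WW, GL, T1].

**Lemma 2.1.** *For $\beta\in\mathrm{Br}_m$, the space $\mathrm{gr}^W_w\mathrm{tr}_m^{t+w}(\beta)$ is the part of bidegree $(t,w)$ in the cohomology of $HH^0$ of the Rouquier complex of $\beta$.*

*Proof.* Convolving the triangles (2) filters $\beta$ with graded pieces $C^t[-t]$. Here $C^t$ is a sum of Bott–Samelson sheaves with shifts of the form $[2p](p)$. Equivariant cohomology is monoidal and fully faithful on Bott–Samelson sheaves, and its values on them are pure [BY, §3]. Hence $\mathrm{Hom}^w(\mathbf 1,C^t)$ is pure of weight $w$, and it is the degree $w$ part of $HH^0$ of the $t$-th Rouquier term.

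These groups form the first page of a spectral sequence converging to $\mathrm{tr}_m(\beta)$. The first differential is Rouquier's. The higher differentials change $w$, so they vanish. ∎

Let $P\subset GL_{m+1}$ be the standard parabolic with Levi factor $GL_m\times GL_1$. Pulling back to $P$ and extending by zero gives a monoidal functor $\mathcal H_m\to\mathcal H_{m+1}$. It is compatible with $\mathrm{Br}_m\subset\mathrm{Br}_{m+1}$, and we omit it from the notation.

**Lemma 2.2.** *Let $M\in\mathcal H_m$ and $\gamma\in\mathrm{Br}_m$, and let $\tau$ be a $\mathrm{Br}_m$-conjugate of $\sigma_m$. Then*
$$\mathrm{tr}_{m+1}(M\tau^{-1}\gamma)=0,\qquad \mathrm{tr}_{m+1}(M\tau\gamma)\cong\mathrm{tr}_m(M\gamma)[-1].$$

*Proof.* By cyclicity we may assume $\tau=\sigma_m$ and $\gamma=1$. We must compute $\mathrm{Hom}^*(\sigma_m^{\pm1},M)$. Since $M$ is supported on the closed set $P$, we may restrict $\sigma_m^{\pm1}$ to $P$.

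The restriction of $\sigma_m$ is zero. By (2), the restriction of $\sigma_m^{-1}$ is the cone of $\pm(x_m-x_{m+1}):\mathbf 1\to\mathbf 1[2](1)$. This class acts injectively on $\mathrm{tr}_{m+1}(M)=\mathrm{tr}_m(M)\otimes\Bbbk[x_{m+1}]$, with cokernel $\mathrm{tr}_m(M)$. ∎

We also need to express the full twist through the unipotent variety. This relation goes back to a point count of Kawanaka; see [T2, BT] for closely related categorical statements.

**Lemma 2.3.** *Let $\mathcal U\subset G=GL_r$ be the unipotent variety. Let $K_r\in\mathcal H_r$ be the $!$-pushforward of $\Bbbk$ under multiplication $\mathcal U\times B\to G$. Then $K_r\cong\Gamma_r^2$.*

*Proof.* We first show that $R\Gamma_c(\mathcal U,M)=0$ whenever $M\in\mathcal H_r$ has zero $!$-restriction to $B$.

Pull $M$ back along the smooth map $G\times G/B\to B\backslash G/B$, $(g,xB)\mapsto x^{-1}gx$, and push it forward to $G$. Call the result $M'$. Base change shows that the costalk $i_1^!M'$ at the identity is zero.

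The perverse constituents of $M'$ are unipotent character sheaves. For $GL_r$ these are all summands of the Grothendieck–Springer sheaf [Lu]. The variety $\mathcal U$ is a fibre of the characteristic polynomial map $G\to T_G/S_r$, where $T_G$ is the diagonal torus. The class of the corresponding point gives a natural transformation
$$i_{\mathcal U}^*[-2r](-r)\to i_{\mathcal U}^!.$$
It is an isomorphism on the Grothendieck–Springer sheaf. Indeed, it commutes with proper pushforward, the map $\widetilde G\to T_G$ is smooth, and the class pulls back to $r!$ times the class of $1\in T_G$. So it is an isomorphism on $M'$, and $i_1^!(M'|_{\mathcal U})=0$.

Conjugation-equivariant complexes on $\mathcal U$ are monodromic for the dilations centred at $1$. The contraction principle therefore gives $R\Gamma_c(\mathcal U,M')=0$. This is the cohomology of a complex on $G/B$ with constant cohomology sheaves and stalk $R\Gamma_c(\mathcal U,M)$. A lowest nonzero cohomology sheaf would contribute to it. Hence $R\Gamma_c(\mathcal U,M)=0$.

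Now the stalk of $K_rM$ at $1$ is $R\Gamma_c(\mathcal U,M)$ for any $M$. Also, the stalk of $N\Delta_{v^{-1}}$ at $1$ is $N_v[-2\ell(v)](-\ell(v))$ for any $N$. Take $N=K_r\Gamma_r^{-1}$ and $M=\Gamma_r^{-1}\Delta_{v^{-1}}$. Then $M$ is the inverse of a positive permutation braid, and this braid is trivial only when $v$ is the longest element.

It follows that $N_v=0$ unless $v$ is longest. For the longest element, $\mathcal U\cap B$ is an affine space of dimension $\ell(v)$, so $N_v=\Bbbk$. Stabilizers in $B\times B$ are connected, so $N\cong\Gamma_r$. ∎

## 3. Affine permutations and braids

Fix $n\ge2$. An *affine permutation* is a bijection $f:\mathbb Z\to\mathbb Z$ with $f(k+n)=f(k)+n$. Its degree is $\frac1n\sum_{k=1}^n(f(k)-k)$. The group of affine permutations is generated by the simple reflections $s_k$, $k\in\mathbb Z/n$, and the length zero element $\omega:k\mapsto k+1$.

In $\mathrm{Br}_n$ put
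$$c=\sigma_1\cdots\sigma_{n-1},\qquad\sigma_0=c\sigma_{n-1}c^{-1},\qquad \xi=\sigma_{n-1}c^{-1}\in\mathrm{Br}_{n-1}.$$
Then $c\sigma_kc^{-1}=\sigma_{k+1}$ for all $k\in\mathbb Z/n$, so the $\sigma_k$ satisfy the affine braid relations. For a reduced expression $f=s_{k_1}\cdots s_{k_l}\omega^d$, we may therefore define
$$E_f=\sigma_{k_1}\cdots\sigma_{k_l}c^d\in\mathrm{Br}_n.$$
These braids satisfy
$$E_{\omega f}=cE_f,\quad E_{f\omega}=E_fc,\quad E_{s_kf}=\sigma_k^{\pm1}E_f,\quad E_{fs_k}=E_f\sigma_k^{\pm1}.\tag{4}$$
The sign is $+$ when the length increases, that is, when $f^{-1}(k)<f^{-1}(k+1)$, respectively $f(k)<f(k+1)$.

A *slice* is a vertical arrangement of points $+_1,\dots,+_n$ and $-_1,\dots,-_n$, each family numbered from the top. We encode it by the function
$$h(j)=\#\{i:\ +_i\text{ lies above }-_j\}.$$
Extended by $h(j+n)=h(j)+n$, this function is weakly increasing on $\mathbb Z$. Put
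$$\mathrm{Adm}(h)=\{f:\ h(j)<f(j)\le h(j)+n\ \text{ for all }j\}.$$

Elements of $\mathrm{Adm}(h)$ correspond to matchings of the $-$ points with the $+$ points. If $-_j$ is matched with $+_i$, then $f(j)=i$ when $-_j$ is the upper point, and $f(j)=i+n$ otherwise. So $\deg f$ is the number of pairs with $+$ on top.

The set $\mathrm{Adm}(h)$ is closed downwards in the Bruhat order. Indeed, if $j<j'$ and $f(j)>f(j')$, then
$$h(j)\le h(j')<f(j')<f(j)\le h(j)+n\le h(j')+n,$$
so exchanging the two values preserves admissibility.

**Lemma 3.1.** *If $g(n)=n$ and $g(k)<n$ for all $k<n$, then $E_g\in\mathrm{Br}_{n-1}$.*

*Proof.* Such a $g$ has degree at most $0$, and we induct on $-\deg g$. Right multiplication by $S_{n-1}$ preserves the hypothesis, and by (4) it preserves the conclusion. So assume $g(1)<\dots<g(n-1)$.

If $g(1)\geq1$, then $g=1$. Otherwise $g(1)<0$. Then $g'=g\omega s_{n-1}$ takes the values $g(2),\dots,g(n-1),g(1)+n,n$ on $1,\dots,n$. It satisfies the hypothesis and has larger degree. Since $g'(n-1)<g'(n)$, we have $E_gc=E_{g'}\sigma_{n-1}$. Thus $E_g=E_{g'}\xi$. ∎

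The following proposition controls crossings of antiparallel strands.

**Proposition 3.2.** *Suppose $-_j$ lies directly above $+_i$ in the slice $h$, and let $h'$ be obtained by exchanging them. For $M\in\mathcal H_n$ put $M^\natural=c^{-i}Mc^{j-n}$.*

(a) *If $f\in\mathrm{Adm}(h)\setminus\mathrm{Adm}(h')$, then $E_f\in\langle E_g:\ g\in\mathrm{Adm}(h'),\ \deg g=\deg f+1\rangle$.*

(b) *If $f\in\mathrm{Adm}(h')\setminus\mathrm{Adm}(h)$, then $E_f^\natural\in\mathrm{Br}_{n-1}$.*

(c) *If $f\in\mathrm{Adm}(h)\cap\mathrm{Adm}(h')$, then $E_f^\natural\in\mathrm{Br}_{n-1}\,\sigma_{n-1}^{-1}\,\mathrm{Br}_{n-1}$.*

*Proof.* We have $h(j)=i-1$ and $h'(j)=i$, and the two functions agree off $j+n\mathbb Z$.

(a) Here $f(j)=i$. Let $y$ subtract $n$ from the integers in $j+n\mathbb Z$ and fix all others. Then $f=f'y$, where $f'\in\mathrm{Adm}(h')$ and $\deg f'=\deg f+1$. The element $y$ has the reduced expression $s_j\cdots s_{n-1}\omega^{-1}s_1\cdots s_{j-1}$, so
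$$E_y=\sigma_j\cdots\sigma_{n-1}\,c^{-1}\,\sigma_1\cdots\sigma_{j-1}=1.$$
Take a reduced expression $f'=s_{k_1}\cdots s_{k_l}\omega^d$. By (4),
$$E_f=\sigma_{k_1}^{\pm1}\cdots\sigma_{k_l}^{\pm1}c^dE_y=\sigma_{k_1}^{\pm1}\cdots\sigma_{k_l}^{\pm1}c^d$$
for some signs. By (3) and (4), both $\sigma_kE_g$ and $\sigma_k^{-1}E_g$ lie in $\langle E_g,E_{s_kg}\rangle$ for any $g$. Hence $E_f\in\langle E_g:g\le f'\rangle$. All these $g$ lie in $\mathrm{Adm}(h')$ and have the degree of $f'$.

For (b) and (c), note that $E_f^\natural=E_g$, where $g(k)=f(k+j-n)-i$. Since $f\in\mathrm{Adm}(h')$, we have $g(n)\ge1$, and $g(k)\le n$ for all $k\le n$.

(b) Here $f(j)=i+n$. So $g(n)=n$, and Lemma 3.1 applies.

(c) Since $f\in\mathrm{Adm}(h)$, we have $g(k)\le n-1$ for all $k\le n$. Choose $u\in S_{n-1}$ with $ug(n)=n-1$. Then Lemma 3.1 applies to $\omega ug$. By (4),
$$E_g\in\mathrm{Br}_{n-1}\,c^{-1}\,\mathrm{Br}_{n-1}=\mathrm{Br}_{n-1}\,\sigma_{n-1}^{-1}\,\mathrm{Br}_{n-1}.\qquad∎$$

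## 4. From periodic complexes to the Hecke category

Let $V_+$ and $V_-$ have bases $u_1,\dots,u_n$ and $v_1,\dots,v_n$. Fix $0\le r\le n$. Let $X$ be the variety of acyclic $2$-periodic differentials
$$d=(a,b),\qquad a:V_+\to V_-,\quad b:V_-\to V_+,\qquad \operatorname{rank}a=r.$$
The group $GL(V_+)\times GL(V_-)$ acts on $X$. Let $\mathcal D$ be the $(B\times B)$-equivariant mixed derived category of $X$. Then $\mathcal H_n$ acts on $\mathcal D$ by convolution, on the left through $V_+$ and on the right through $V_-$.

The double coset $S_n\omega^rS_n$ consists of the $f$ of degree $r$ with $1\le f(j)\le2n$ for $1\le j\le n$. For such $f$ define $d_f\in X$ by
$$bv_j=u_i\ \text{ if }f(j)=i\le n,\qquad au_i=v_j\ \text{ if }f(j)=i+n,$$
with all other basis vectors sent to zero. Let $O_f$ be the $(B\times B)$-orbit of $d_f$, and let $D_f\in\mathcal D$ be the extension by zero of $\Bbbk_{O_f}$.

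Given a slice $h$, place $u_i$ at $+_i$ and $v_j$ at $-_j$. Let $X_h\subset X$ be the closed subset where $d$ sends each basis vector into the span of those below it. By the Barannikov normal form [Su1, Lemma 4.5],
$$X_h=\bigsqcup_{f\in\mathrm{Adm}(h),\ \deg f=r}O_f.$$
Stabilizers are unit groups of algebras, so they are connected. Hence, over $\overline{\mathbb F}_q$, the corresponding $D_f$ generate all objects supported on $X_h$.

**Lemma 4.1.** *Let $f\in S_n\omega^rS_n$ and $1\le i<n$. Then $D_{s_if}\cong\sigma_i^{\pm1}D_f$ and $D_{fs_i}\cong D_f\sigma_i^{\pm1}$, with the signs of (4).*

*Proof.* The two statements are symmetric, and $\sigma_i$ is invertible. So it suffices to prove the first when $f^{-1}(i)<f^{-1}(i+1)$.

The images under $b$ and the preimages under $a$ of the standard flag of $V_-$ form a flag of $V_+$. For $d_f$, its members are the spans of $\{u_k:f^{-1}(k)\ge p\}$. In the subquotient with basis $u_i,u_{i+1}$, this flag induces the line spanned by $u_{i+1}$. Therefore the stabilizer of $d_f$ in $P_i\times B$ lies in $B\times B$. Equivalently, the action map $P_i\times^BO_f\to X$ is injective.

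The image of this stabilizer in the first factor contains the root subgroup $u_i\mapsto u_i+xu_{i+1}$. If $u_i$ and $u_{i+1}$ are both sources or both targets of $d_f$, apply the same transformation to their partners in $V_-$. Otherwise $u_i$ is a source and $u_{i+1}$ is a target, and the transformation already fixes $d_f$.

So $Bs_iB\times^BO_f$ is a single $(B\times B)$-orbit, and it maps bijectively onto $O_{s_if}$. This gives $\sigma_iD_f\cong D_{s_if}$. ∎

Identify $GL_n$ with the set of isomorphisms $g:V_-\to V_+$. Define
$$Z=\{(g,a,b)\in GL_n\times X:\ bg^{-1}b=b,\ \ ga\text{ is unipotent on }V_+/\ker a\},$$
with projections $\pi_1$ to $GL_n$ and $\pi_2$ to $X$. Put
$$\Psi=\pi_{1!}\pi_2^*:\mathcal D\to\mathcal H_n.$$
Both projections are $GL(V_+)\times GL(V_-)$-equivariant. So $\Psi$ commutes with left and right convolution, by base change. It is also linear over the equivariant cohomology ring of a point.

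Let $\kappa\in S_n$ be the permutation $k\mapsto k+r \bmod n$. We use the standard braid identity
$$c^r=(\Gamma_r^2\boxtimes1_{n-r})\,\tilde\kappa=\tilde\kappa\,(1_{n-r}\boxtimes\Gamma_r^2),\tag{5}$$
where $\boxtimes$ places braids side by side.

**Proposition 4.2.** *$\Psi(D_f)\cong E_f$ for all $f\in S_n\omega^rS_n$.*

*Proof.* By Lemma 4.1 and (4), it suffices to treat $f=\omega^r$.

Split $V_+$ into blocks of sizes $(r,n-r)$ and $V_-$ into blocks of sizes $(n-r,r)$. On $O_{\omega^r}$, each of $a$ and $b$ kills the second block of its source and maps the first block onto the second block of its target. The resulting maps $(\bar a,\bar b)$ form an arbitrary pair of invertible lower triangular matrices, of sizes $r$ and $n-r$.

Write $g$ in blocks $g_{11},g_{12},g_{21},g_{22}$. The equation $bg^{-1}b=b$ says that $g_{12}$ is invertible and that
$$\bar b=g_{21}-g_{22}g_{12}^{-1}g_{11}.$$
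The second condition defining $Z$ says that $g_{12}\bar a$ is unipotent. Let $\Omega$ be the open set where $g_{12}$ is invertible. Then $\Psi(D_{\omega^r})$ is the extension by zero of the pullback of $K_r\boxtimes\mathbf 1$ under
$$\Omega\to GL_r\times GL_{n-r},\qquad g\mapsto(g_{12},\ g_{21}-g_{22}g_{12}^{-1}g_{11}).$$

Let $Q$ be the standard parabolic of type $(r,n-r)$. Multiplication identifies $Q\times^BB\kappa B$ with $\Omega$. Every $g\in\Omega$ is uniquely $p\kappa u$, with $p\in Q$ and $u$ block lower unitriangular of type $(n-r,r)$. The displayed map sends $g$ to the Levi part of $p$. Hence $\Psi(D_{\omega^r})\cong K_r\Delta_\kappa$. By Lemma 2.3 and (5), this is $c^r$. ∎

## 5. Fronts

### 5.1. Standard position

The stable isomorphisms relating the algebras of Legendrian isotopic fronts respect the grading by pairs of components [Ng, §2]. So do the isomorphisms that move base points [Su1, §4.3]. The augmentation varieties of two such fronts thus become $T_\Lambda$-equivariantly isomorphic after multiplication by linear representations. By the Thom isomorphism, it suffices to prove Theorem A for one front in each isotopy class.

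Label leftward strands $+$ and rightward strands $-$. By Reidemeister II moves, a left cusp can be pulled along any generic leftward path, and similarly for right cusps. So we may assume that the front consists of $n\ge2$ nested left cusps, then $N$ crossings, then $n$ nested right cusps. We may also assume that at each end the cusps with $+$ on top are the innermost ones. Let their numbers be $r_L$ and $r_R$. Counting up and down cusps gives $\mathrm{rot}(\Lambda)=\pm(r_L-r_R)$.

Number the crossings $1,\dots,N$ **from right to left**, and let $h_0,\dots,h_N$ be the slices, so that crossing $k$ lies between $h_{k-1}$ and $h_k$. There are four kinds of crossing:

- crossings of $+_i$ with $+_{i+1}$;
- crossings of $-_j$ with $-_{j+1}$;
- *rising* crossings, where $(h_{k-1},h_k)=(h,h')$ in the notation of Proposition 3.2;
- *falling* crossings, where $(h_{k-1},h_k)=(h',h)$.

The first two kinds are positive and have even degree. The last two are negative and have odd degree.

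Let $Y$ be the augmentation variety with a base point at every right cusp. By [Su1, Lemma 5.2], it has the following description.

The left cusps give a differential $d^L$ on $V_+\oplus V_-$ that matches the two strands of each cusp with coefficient $\pm1$. Move to the right. At an even crossing, the differential is conjugated by a matrix depending on the value of the augmentation there. These matrices form a set of representatives of $B\backslash BsB$, for the corresponding simple reflection $s$ in $GL(V_+)$ or $GL(V_-)$. At an odd crossing, the coefficient between the two crossing strands must vanish, and the differential is unchanged. Finally, the differential reached at the right cusps must have the nested matching as its Barannikov type. It then determines the values at the base points.

The rank of $a$ never changes in this process. So if $r_L\neq r_R$, then $Y$ and its subvariety $\mathrm{Aug}(\Lambda)$ are empty. In this case Theorem A follows from (1).

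From now on assume $r_L=r_R=r$. Then $h_0=h_N$ is the slice $-^{n-r}+^r-^r+^{n-r}$. There are equally many rising and falling crossings, say $e$ of each. The set $\mathrm{Adm}(h_0)$ has no element of degree greater than $r$, and its elements of degree $r$ are the $\omega^rv$ with $v\in S_{n-r}\times S_r$.

The nested matching $f_\circ$ corresponds to the longest such $v$. Its orbit is open in $X_{h_0}\cong GL_r\times GL_{n-r}$. Put
$$D=D_{f_\circ},\qquad E=E_{f_\circ}=c^r(\Gamma_{n-r}\boxtimes\Gamma_r).$$

### 5.2. The cohomology of the augmentation variety

Define a functor $G_k$ from objects supported on $X_{h_{k-1}}$ to objects supported on $X_{h_k}$. For the two kinds of even crossing, let $G_k(M)=\sigma_iM$ and $G_k(M)=M\sigma_j$ respectively. For an odd crossing, restrict $M$ to the closed subset $X_{h_{k-1}}\cap X_{h_k}$ and extend by zero.

Let $T=\mathbb G_m^n$ be the torus that scales the pair of basis vectors at each left cusp. The stabilizer of $d^L\in O_{f_\circ}$ is the semidirect product of $T$ and a unipotent group. By base change and the description of $Y$, the stalk of $G_N\cdots G_1D$ at $d^L$ is $R\Gamma_c(Y)$, equivariantly for $T$. Since $O_{f_\circ}$ is open in $X_{h_N}$, we obtain
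$$\mathrm{Hom}^*(D,G_N\cdots G_1D)\cong H^*_{c,T}(Y).\tag{6}$$

The value at a right cusp has $T$-weight $(z_p/z_{p'})^{\pm1}$, where $p,p'$ are the left cusps joined to it. Form the graph with the left cusps as vertices and the right cusps as edges. It is a union of $\nu$ cycles.

Keep one base point on each cycle. The other $n-\nu$ edges form a spanning forest, so their weights define a split surjection $T\to\mathbb G_m^{n-\nu}$ with kernel $T_\Lambda$. Setting those $n-\nu$ values equal to $1$ gives $\mathrm{Aug}(\Lambda)$. Hence $Y\cong T\times^{T_\Lambda}\mathrm{Aug}(\Lambda)$. Since $H^*_{c,\mathbb G_m}(\mathbb G_m)=\Bbbk[-1]$,
$$H^*_{c,T}(Y)\cong H^*_{c,T_\Lambda}(\mathrm{Aug}(\Lambda))[\nu-n].\tag{7}$$

### 5.3. A braid whose closure is $\Lambda$

Let $m_k$ be $n$ plus the number of falling crossings of index greater than $k$. Thus $m_0=n+e$ and $m_N=n$. For $m\ge n$ put
$$\tau_m=(\sigma_m\cdots\sigma_{n+1})\,\sigma_n\,(\sigma_m\cdots\sigma_{n+1})^{-1}=(\sigma_{m-1}\cdots\sigma_n)^{-1}\sigma_m\,(\sigma_{m-1}\cdots\sigma_n).$$
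The first expression shows that $\tau_m$ commutes with $\mathrm{Br}_{n-1}$ and satisfies the braid relation with $\sigma_{n-1}$. The second shows that it is a $\mathrm{Br}_m$-conjugate of $\sigma_m$.

Attach to crossing $k$ two braids $\alpha_k,\beta_k\in\mathrm{Br}_{m_{k-1}}$:

| crossing | $\alpha_k$ | $\beta_k$ |
|---|---|---|
| $+_i,\ +_{i+1}$ | $\sigma_i$ | $1$ |
| $-_j,\ -_{j+1}$ | $1$ | $\sigma_j$ |
| rising | $1$ | $1$ |
| falling, at $+_i,\ -_j$ | $c^i\tau_{m_k}^{-2}c^{-i}$ | $c^{j-n}\tau_{m_k}c^{n-j}$ |

**Proposition 5.1.** *The closure of*
$$\beta=E^{-1}\alpha_N\cdots\alpha_1\,E\,\beta_1\cdots\beta_N\in\mathrm{Br}_{n+e}$$
*is smoothly isotopic to $\Lambda$, and $\mathrm{wr}(\beta)-(n+e)=tb(\Lambda)$.*

*Proof.* If there are $N_+$ even crossings, then $\mathrm{wr}(\beta)=N_+-e$ and $tb(\Lambda)=N_+-2e-n$. This proves the second claim.

For the first, rotate $\mathbb R^3$ by $\pi$ about the $z$-axis. This preserves the contact form and reflects the front, so the slices now run from left to right. Recall that at a crossing of a front the descending strand is in front.

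Take the part of the link to the left of the $k$-th slice. Move its $-$ endpoints to the top, passing them in front of the $+$ endpoints and keeping the order within each sign. Regard the result as an $(n,n)$-tangle $\Theta'_k$, with $-_j$ as the $j$-th input and $+_i$ as the $(n+1-i)$-th output. Thus $n$ nested arcs represent the identity braid. We write products of tangles with outputs on the left, and put $\Theta_k=\Gamma_n\Theta'_k$.

*The two ends.* In $\Theta'_0$ the inner $r$ arcs form the blackboard cable of a positive kink. So $\Theta_0'=1_{n-r}\boxtimes\Gamma_r^2$. Since $\Gamma_n=\tilde\kappa(\Gamma_{n-r}\boxtimes\Gamma_r)$, identity (5) gives $\Theta_0=E$. The arcs at the right end are the mirror image of those at the left end. Hence $\Lambda$ is the closure of $E^{-1}\Theta_N$.

*Even and rising crossings.* An even crossing gives $\Theta_k=\sigma_i\Theta_{k-1}$ or $\Theta_k=\Theta_{k-1}\sigma_j$. At a rising crossing, $-_j$ descends in front of $+_i$. Moving it back up in front undoes the crossing, so $\Theta_k=\Theta_{k-1}$.

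*A clasp as a partial closure.* For an $(n,n)$-tangle $\Theta$, let $\mathrm{Cl}(\Theta)$ be obtained by twisting its $n$-th input and $n$-th output around each other with two negative crossings. This operation commutes with left and right multiplication by $\mathrm{Br}_{n-1}$.

We claim that $\mathrm{Cl}(\Theta)$ is obtained from $\sigma_n^{-2}\Theta\sigma_n$ by closing strand $n+1$. In that partial closure, follow the $n$-th incoming strand until it enters $\Theta$. It crosses itself, then the outgoing strand twice, then itself again. It is on one side (over or under) at the first two passages and on the other side at the last two. So its two halves lie on opposite sides of a plane containing the outgoing strand, and they can be straightened independently. This removes the self-crossing and leaves two negative crossings, as claimed.

*Falling crossings.* Here $-_j$ moves up behind $+_i$, whereas in forming $\Theta'_{k-1}$ it moves up in front. So $\Theta'_k$ is obtained from $\Theta'_{k-1}$ by a twist with two negative crossings. The twist is along the arc from $-_j$ to $+_i$ that passes behind $-_{j+1},\dots,-_n$ and in front of $+_1,\dots,+_{i-1}$. Shrinking this arc to the middle gives
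$$\Theta_k=x\,\mathrm{Cl}(x^{-1}\Theta_{k-1}y^{-1})\,y,\qquad x=\sigma_{i-1}\cdots\sigma_1\Gamma_n,\quad y=\sigma_{n-1}\cdots\sigma_j.$$
We have $\Gamma_n=c\,\Gamma_{n-1}$, and for $1\le p<n$,
$$\sigma_pc^p=c^{p+1}\xi,\qquad c^{n-p-1}\sigma_p=\xi c^{n-p}.$$
By induction, $x\in c^i\mathrm{Br}_{n-1}$ and $y\in\mathrm{Br}_{n-1}c^{n-j}$. Therefore
$$\Theta_k=c^i\,\mathrm{Cl}(c^{-i}\Theta_{k-1}c^{j-n})\,c^{n-j}.$$

Finally, replacing $\sigma_n$ by $\tau_m$ in $\sigma_n^{-2}\Theta\sigma_n$ conjugates it by $\sigma_m\cdots\sigma_{n+1}$. When strand $m+1$ is closed, the closing arc passes the strands $n+1,\dots,m$ twice on the same side, and can be pulled off them. The result is $\mathrm{Cl}(\Theta)$ together with $m-n$ trivial strands.

By induction on $k$, closing the strands of index greater than $m_k$ in $\alpha_k\cdots\alpha_1E\beta_1\cdots\beta_k$ gives $\Theta_k$ together with $m_k-n$ trivial strands. The case $k=N$ proves the proposition. ∎

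## 6. Proof of Theorem A

For $0\le k\le N$ define a cohomological functor on $\mathcal H_n$ by
$$\varphi_k(M)=\mathrm{tr}_{m_k}\big(E^{-1}\alpha_N\cdots\alpha_{k+1}\,M\,\beta_{k+1}\cdots\beta_N\big).$$

**Proposition 6.1.** *For each $k$ the following hold.*

(i) *$\varphi_k(E_f)=0$ for every $f\in\mathrm{Adm}(h_k)$ with $\deg f>r$.*

(ii) *For every $M\in\mathcal D$ supported on $X_{h_k}$ there is a Frobenius-equivariant isomorphism*
$$\varphi_k(\Psi M)\cong\mathrm{Hom}^*(D,G_N\cdots G_{k+1}M)\,[m_k-n](m_k-n).$$

*Proof.* We use descending induction on $k$.

*The case $k=N$.* Statement (i) is vacuous. Since $\varphi_N=\mathrm{Hom}^*(E,-)$ and $E\cong\Psi D$, it suffices for (ii) to show that
$$\Psi:\mathrm{Hom}^*(D,M)\to\mathrm{Hom}^*(\Psi D,\Psi M)$$
is an isomorphism. We may check this on the generators $M=D_{\omega^rv}$, $v\in S_{n-r}\times S_r$. Let $v_\circ$ be the longest element of this group. By Proposition 4.2, the target is $\mathrm{Hom}^*(\Delta_{v_\circ},\Delta_v)$.

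If $v\ne v_\circ$, both sides vanish. This is because $O_{f_\circ}$ is open in $X_{h_N}$, and $Bv_\circ B$ is open in the corresponding parabolic subgroup.

If $v=v_\circ$, both sides are free of rank one over $R=H^*(BB)$, acting through the left copy of $B$, and both are generated by the identity. For the source, this holds because $T$ maps isomorphically onto the diagonal torus of $GL(V_+)$. For the target, it holds because $E$ is invertible. As $\Psi$ is $R$-linear, the map is an isomorphism.

Now assume both statements for $k$. We prove them for $k-1$.

*Even crossing.* Suppose the strands are $+_i$ and $+_{i+1}$; the other case is symmetric. Then $\varphi_{k-1}(M)=\varphi_k(\sigma_iM)$. The set $\mathrm{Adm}(h_{k-1})=\mathrm{Adm}(h_k)$ is stable under $f\mapsto s_if$, and $\sigma_iE_f\in\langle E_f,E_{s_if}\rangle$. This gives (i). Statement (ii) holds because $\Psi$ commutes with convolution.

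For an odd crossing and $M$ supported on $X_{h_{k-1}}$, we use the triangle
$$M^\circ\to M\to G_kM.$$
Over $\overline{\mathbb F}_q$, the object $M^\circ$ is generated by the $D_f$ with $f\in\mathrm{Adm}(h_{k-1})\setminus\mathrm{Adm}(h_k)$ and $\deg f=r$. By Proposition 4.2, $\Psi M^\circ$ is generated by the corresponding $E_f$.

*Rising crossing.* Here $\varphi_{k-1}=\varphi_k$. Let $f\in\mathrm{Adm}(h_{k-1})\setminus\mathrm{Adm}(h_k)$ have degree at least $r$. Proposition 3.2(a) and statement (i) for $k$ give $\varphi_k(E_f)=0$.

The cases $\deg f>r$, together with (i) for $k$, prove (i) for $k-1$. The case $\deg f=r$ gives $\varphi_k(\Psi M^\circ)=0$. Hence $\varphi_{k-1}(\Psi M)\cong\varphi_k(\Psi G_kM)$, which proves (ii).

*Falling crossing.* Put $m=m_k$ and $\tau=\tau_m$. There are $x,y\in\mathrm{Br}_m$ such that, for all $F\in\mathcal H_n$,
$$\varphi_k(F)=\mathrm{tr}_m(xF^\natural y),\qquad \varphi_{k-1}(F)=\mathrm{tr}_{m+1}(x\tau^{-2}F^\natural\tau y).$$
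Define also
$$\psi(F)=\mathrm{tr}_{m+1}(x\tau^{-1}F^\natural\tau y).$$
By (3) there is a map $\mathbf 1\to\tau^{-2}[-2](-1)$ with cone in $\langle\tau^{-1}\rangle$. Using Lemma 2.2, we conclude that
$$\psi(F)=0\ \Longrightarrow\ \varphi_{k-1}(F)\cong\mathrm{tr}_{m+1}(xF^\natural\tau y)[2](1)\cong\varphi_k(F)[1](1).\tag{$*$}$$

If $f\in\mathrm{Adm}(h_{k-1})\setminus\mathrm{Adm}(h_k)$, then $E_f^\natural$ commutes with $\tau$ by Proposition 3.2(b). So by Lemma 2.2,
$$\varphi_{k-1}(E_f)=\mathrm{tr}_{m+1}(xE_f^\natural\tau^{-1}y)=0.$$

If $f\in\mathrm{Adm}(h_{k-1})\cap\mathrm{Adm}(h_k)$, then Proposition 3.2(c) gives $E_f^\natural=\gamma\sigma_{n-1}^{-1}\gamma'$ with $\gamma,\gamma'\in\mathrm{Br}_{n-1}$. The braid relation gives
$$\tau^{-1}E_f^\natural\tau=\gamma\,\sigma_{n-1}\tau^{-1}\sigma_{n-1}^{-1}\,\gamma'.$$
So $\psi(E_f)=0$, again by Lemma 2.2.

These two vanishing statements, with $(*)$ and (i) for $k$, prove (i) for $k-1$. They also give $\varphi_{k-1}(\Psi M^\circ)=0$ and $\psi(\Psi G_kM)=0$. Hence
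$$\varphi_{k-1}(\Psi M)\cong\varphi_{k-1}(\Psi G_kM)\cong\varphi_k(\Psi G_kM)[1](1),$$
which proves (ii). ∎

Take $k=0$ and $M=D$. Since $\varphi_0(\Psi D)=\varphi_0(E)=\mathrm{tr}_{n+e}(\beta)$, formulas (6) and (7) give
$$\mathrm{tr}_{n+e}(\beta)\cong H^*_{c,T_\Lambda}(\mathrm{Aug}(\Lambda))\,[e+\nu-n](e).$$
By Proposition 5.1, Hochschild degree $0$ for $\beta$ is $a$-degree $tb(\Lambda)$. So Lemma 2.1 gives
$$\mathrm{gr}^W_wH^k_{c,T_\Lambda}(\mathrm{Aug}(\Lambda))\cong KR^{tb(\Lambda)}(\Lambda)^{\,k-w+n+e-\nu,\ w-2e},\tag{8}$$
where the bigrading is that of the Rouquier complex of $\beta$. This proves Theorem A. ∎

## 7. Tangles and consequences

**Proof of Theorem B.** Let $\rho$ be a matching of the $+$ points with the $-$ points of a slice. We construct a tangle $\mathcal R_\rho$ that closes the slice off to the right, using only odd crossings and right cusps.

If two adjacent points are matched, join them by a marked right cusp and continue with the remaining points. Otherwise choose a matched pair, say with $+$ on top; the other case is symmetric. Repeatedly cross an adjacent pair that has $+$ above $-$, transporting $\rho$, and stop as soon as two adjacent points are matched. This must happen before all the $-$ points reach the top, because the ends of the chosen pair never cross each other. So the construction terminates.

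By [Su1, §5], a differential extends across an odd crossing exactly when its Barannikov type does not match the two strands. It extends across a marked right cusp exactly when its type does match them. In both cases the extension is unique and the type is transported. Hence a differential extends over $\mathcal R_\rho$ exactly when its type is $\rho$, and then it does so uniquely.

Let $\mathcal L_\rho$ be the left-right reflection of $\mathcal R_\rho$, without base points. It has exactly one augmentation, and this restricts to $\epsilon_\rho$ up to signs. The signs can be removed by rescaling the strands, because every right cusp is marked.

Put $\widehat{\mathcal T}=\mathcal L_{\rho_L}\circ\mathcal T\circ\mathcal R_{\rho_R}$. By the gluing property [Su1, §4.1], $\mathrm{Aug}_2(\mathcal T,\epsilon_{\rho_L},\rho_R)$ is isomorphic to the augmentation variety of $\widehat{\mathcal T}$ with its $b+n_R/2$ base points. Each additional base point on a component contributes a factor $\mathbb G_m$ [Su1, §4.3]. Therefore
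$$\mathrm{Aug}_2(\mathcal T,\epsilon_{\rho_L},\rho_R)\cong\mathrm{Aug}(\widehat{\mathcal T})\times\mathbb G_m^{\,b+n_R/2-\nu}.$$
Let $T_{\widehat{\mathcal T}}$ act on the first factor, and apply Theorem A. ∎

**Proof of Corollary C.** By [HR], a $2$-graded ruling exists exactly when $\mathrm{Aug}(\Lambda)$ is nonempty. A nonempty variety has $H_c^*\neq0$, and its lowest nonzero group survives in the spectral sequence $H^*(BT_\Lambda)\otimes H_c^*\Rightarrow H^*_{c,T_\Lambda}$. So Theorem A shows that 1 and 2 are equivalent. The equivalence of 2 and 3 is [Ru]. ∎

**Proof of Corollary D.** For a knot, $T_\Lambda$ acts trivially, so $H^*_{c,T_\Lambda}=H^*_c\otimes\Bbbk[x]$. By (1), $KR^{tb-2}=0$, so $\overline{KR}^{tb-1}=0$ and $KR^{tb}=\overline{KR}^{tb+1}\otimes\Bbbk[x]$. On both sides $x$ has bidegree $(t,w)=(0,2)$. Cancelling this factor in Theorem A proves 1.

The symmetry theorem of Gorsky–Hogancamp–Mellit [GHM] says that, after recentring $w$, the parts of $\overline{KR}^A$ in bidegrees $(t,-2p)$ and $(t-2p,2p)$ have the same dimension. Together with 1, this gives 2.

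By [HR, Theorem 3.4], for a nearly plat front $\mathrm{Aug}(\Lambda)$ is the disjoint union, over the $2$-graded rulings $\rho$, of pieces $\mathbb G_m^{1-\chi(\rho)}\times\mathbb A^{r(\rho)}$. These pieces arise from successive splittings into an open and a closed part, one crossing at a time. The long exact sequences of compactly supported cohomology give
$$\dim H_c^*(\mathrm{Aug}(\Lambda))\le\sum_\rho2^{1-\chi(\rho)}=2R_\Lambda^2(2).$$
Together with 1, this gives 3. ∎

## References

- [ABS] B. H. An, Y. Bae, T. Su, *Augmentations and ruling polynomials for Legendrian graphs*, arXiv:1911.11563.
- [BT] R. Bezrukavnikov, K. Tolmachov, *Monodromic model for Khovanov–Rozansky homology*, arXiv:2008.11379.
- [BY] R. Bezrukavnikov, Z. Yun, *On Koszul duality for Kac–Moody groups*, Represent. Theory 17 (2013).
- [CGGS] R. Casals, E. Gorsky, M. Gorsky, J. Simental, *Algebraic weaves and braid varieties*, arXiv:2012.06931; *Positroid links and braid varieties*, arXiv:2105.13948.
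- [CP] O. Capovilla-Searle, Y. Pan, *On ruling polynomials of Legendrian links*, arXiv:2608.18255.
- [DGR] N. Dunfield, S. Gukov, J. Rasmussen, *The superpolynomial for knot homologies*, Experiment. Math. 15 (2006).
- [E] B. Elias, *Gaitsgory's central sheaves via the diagrammatic Hecke category*, arXiv:1811.06188.
- [GH] M. Gorsky, F. Haiden, *Counting in Calabi–Yau categories, with applications to Hall algebras and knot polynomials*, arXiv:2409.10154.
- [GHM] E. Gorsky, M. Hogancamp, A. Mellit, *Tautological classes and symmetry in Khovanov–Rozansky homology*, Duke Math. J. 173 (2024).
- [GL] P. Galashin, T. Lam, *Positroids, knots, and $q,t$-Catalan numbers*, arXiv:2012.09745.
- [Ha] F. Haiden, *Flags and tangles*, Quantum Topol. 12 (2021).
- [HR] M. B. Henry, D. Rutherford, *Ruling polynomials and augmentations over finite fields*, J. Topol. 8 (2015).
- [Kh] M. Khovanov, *Triply-graded link homology and Hochschild homology of Soergel bimodules*, Internat. J. Math. 18 (2007).
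- [KLS] A. Knutson, T. Lam, D. Speyer, *Positroid varieties: juggling and geometry*, Compos. Math. 149 (2013).
- [KR] M. Khovanov, L. Rozansky, *Matrix factorizations and link homology II*, Geom. Topol. 12 (2008).
- [LR] C. Leverson, D. Rutherford, *Satellite ruling polynomials, DGA representations, and the colored HOMFLY-PT polynomial*, Quantum Topol. 11 (2020).
- [Lu] G. Lusztig, *Character sheaves I–V*, Adv. Math. (1985–1986).
- [Ng] L. Ng, *Computable Legendrian invariants*, Topology 42 (2003).
- [Ro] R. Rouquier, *Categorification of $\mathfrak{sl}_2$ and braid groups*, Contemp. Math. 406 (2006).
- [Ru] D. Rutherford, *Thurston–Bennequin number, Kauffman polynomial, and ruling invariants of a Legendrian link: the Fuchs conjecture and beyond*, Int. Math. Res. Not. (2006), Art. ID 78591.
- [STZ] V. Shende, D. Treumann, E. Zaslow, *Legendrian knots and constructible sheaves*, Invent. Math. 207 (2017).
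- [Su1] T. Su, *Ruling polynomials and augmentations for Legendrian tangles*, arXiv:1707.04948.
- [Su2] T. Su, *A Hodge-theoretic study of augmentation varieties associated to Legendrian knots/tangles*, Ph.D. thesis, UC Berkeley, 2018.
- [T1] M.-T. Q. Trinh, *From the Hecke category to the unipotent locus*, arXiv:2106.07444.
- [T2] M.-T. Q. Trinh, *Unipotent elements and twisting in link homology*, arXiv:2210.09051.
- [Wu] H. Wu, *Braids, transversal links and the Khovanov–Rozansky theory*, Trans. Amer. Math. Soc. 360 (2008).
- [WW] B. Webster, G. Williamson, *A geometric construction of colored HOMFLYPT homology*, Geom. Topol. 21 (2017).
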